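\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{que}{Question}
\numberwithin{equation}{section}
\numberwithin{prop}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}

\begin{document}
\title[The Navier--Stokes limit of the Einstein equations]{The incompressible Navier--Stokes limit of the Einstein equations for anti-de Sitter black branes}
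\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solution of the incompressible Navier--Stokes equations on the two-torus with analytic initial data is, for a positive time, the hydrodynamic limit of exact solutions of the vacuum Einstein equations with negative cosmological constant. The spacetimes have flat conformal boundary, extend into a trapped region, and exist on the viscous time scale. The Reynolds number is arbitrary. This establishes, in four spacetime dimensions, the correspondence found formally by Bhattacharyya--Minwalla--Wadia \cite{BMW}.
\end{abstract}

\maketitle

\section{Introduction}
Let $\TT^2=\RR^2/2\pi\ZZ^2$ and $\TT^2_\e=\RR^2/2\pi\e^{-1}\ZZ^2$. We study the vacuum Einstein equations
\begin{equation}\label{einstein}
\Ric(g)=-3g
\end{equation}
for Lorentzian metrics written in ingoing Bondi coordinates $v\in\RR$, $z>0$, $x\in\TT^2_\e$:
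\begin{equation}\label{bondi}
g=z^{-2}\Big(-e^{2\beta}(F\,dv^2+2\,dv\,dz)+h_{AB}(dx^A-U^Adv)(dx^B-U^Bdv)\Big),\quad \det h=1.
\end{equation}
The \emph{black brane} is the solution with $\beta=0$, $U=0$, $h=I$ and $F=f:=1-z^3$. Its horizon is $\{z=1\}$. At the conformal boundary $\{z=0\}$ we require that $z^2g$ is smooth and
\begin{equation}\label{bc}
\beta=O(z^4),\quad U=z^3p+O(z^4),\quad h=I+z^3\Pi+O(z^4),\quad F=f-z^3m+O(z^4),
\end{equation}
where $p,\Pi,m$ are functions of $(v,x)$. Thus the boundary metric is exactly $-dv^2+dx^2$, which is the usual reflecting boundary condition. The boundary stress tensor \cite{BK} is, up to a normalizing constant,
\[
T^{00}=\tfrac23(1+m),\qquad T^{0A}=p^A,\qquad T^{AB}=\tfrac13(1+m)\delta^{AB}+\Pi^{AB}.
\]

We compare $T$ with a solution $u(\tau,X)$, $P(\tau,X)$ of the Navier--Stokes equations
\begin{equation}\label{ns}
\partial_\tau u+u\cdot\nabla u+\nabla P=\tfrac13\Delta u,\qquad \dv u=0,\qquad X\in\TT^2,
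\end{equation}
where the additive constant in $P$ is fixed by $\int_{\TT^2}(P+\frac12|u|^2)\,dX=0$. Our main theorem is the following.

\begin{thm}\label{thm:main}
Let $(u,P)$ be the smooth solution of \eqref{ns} with a real-analytic initial velocity. There are $\tau_*>0$ and $z_*>1$ such that, for every sufficiently small $\e>0$, the Einstein equations \eqref{einstein} have a smooth solution of the form \eqref{bondi}, \eqref{bc} on
\[
0\le v\le\tau_*\e^{-2},\qquad 0<z\le z_*,\qquad x\in\TT^2_\e,
\]
whose stress tensor satisfies
\begin{align*}
T^{00}&=\tfrac23+\e^2(2P+|u|^2)+O(\e^4),\qquad T^{0A}=\e u^A+O(\e^3),\\
T^{AB}&=\tfrac13\delta^{AB}+\e^2\big(P\delta^{AB}+u^Au^B-\tfrac13(\nabla^Au^B+\nabla^Bu^A)\big)+O(\e^4).
\end{align*}
Here $u,P$ are evaluated at $(\tau,X)=(\e^2v,\e x)$. Uniformly in the same region,
\[
U=\e z^3u+O(\e^3),\qquad F=f+O(\e^2),\qquad h=I+O(\e^2),\qquad\beta=O(\e^4),
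\]
and the tori $\{v=\mathrm{const},\ z=z_*\}$ are trapped.
\end{thm}

No smallness is assumed of $u$. The time $\tau_*$ depends only on the width of a strip to which the initial velocity extends and on its norm there. The proof gives an expansion to any order on the same time interval, which we state as Theorem \ref{thm:expansion}. In physical units the stress tensor is $3T/(16\pi G)$ and the entropy density is $1/(4G)$, so the viscosity in Theorem \ref{thm:main} is $1/(4\pi)$ times the entropy density. This is the ratio first computed, in five dimensions, by Policastro--Son--Starinets \cite{PSS}.

The fluid/gravity correspondence of Bhattacharyya--Hubeny--Minwalla--Rangamani \cite{BHMR} assigns a derivative expansion of a black brane metric to a relativistic fluid. See Van Raamsdonk \cite{VR} for four dimensions and \cite{HMR} for a survey. Bhattacharyya--Minwalla--Wadia \cite{BMW} took the scaling limit used above and concluded that every solution of the incompressible Navier--Stokes equations is a scaling limit of solutions of the Einstein equations. Their metrics solve \eqref{einstein} only to cubic order in $\e$, see \cite[Section 4.1]{BMW}. Bredberg--Keeler--Lysov--Strominger \cite{BKLS} found an analogue with zero cosmological constant, and Comp\`ere--McFadden--Skenderis--Taylor \cite{CMST} extended it to all orders as a formal series. There is also numerical evidence for the correspondence, for instance in Adams--Chesler--Liu \cite{ACL}. To our knowledge, it has remained open whether these expansions approximate exact solutions on the time scale $\e^{-2}$, on which $u$ evolves.

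The length of this time interval is the difficulty. The existence theorems of Friedrich \cite{Fr} and Enciso--Kamran \cite{EK} are local in $v$. One would like to say that all non-hydrodynamic modes are quickly absorbed by the horizon, but waves travelling along the boundary are damped arbitrarily slowly; see Dunn--Warnick \cite{DW1} and, for a recent numerical study, Crump--Santos \cite{CS}. Dunn--Warnick \cite{DW2} proved nonlinear stability of the black brane under perturbations that are invariant along the torus, a class which excludes non-constant flows. For spherical horizons, Graf--Holzegel \cite{GH} proved linear stability, while Kehle--Moschidis \cite{KM} exhibited weakly turbulent behaviour of nonlinear waves.

Our strategy has a counterpart in kinetic theory. We correct a truncated expansion, as Caflisch \cite{Ca} and De Masi--Esposito--Lebowitz \cite{DEL} did for the Boltzmann equation, and we use a shrinking radius of analyticity, as Nishida \cite{Ni} did on the Euler time scale. To reach the viscous scale, the radius in $x$ may shrink only at speed $O(\e)$, far below the speed of light. This leaves no room for a loss in the main linear estimate.

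Theorem \ref{thm:main} is local in the fluid time $\tau$, although \eqref{ns} is globally well posed. We do not answer the following.
\begin{que}
Does Theorem \ref{thm:main} hold for every $\tau_*$, for initial data that are only smooth, and in higher dimensions?
\end{que}

Here is the plan. In section \ref{sec2} we reduce the linearized equations to a Regge--Wheeler equation coupled to an ordinary differential equation on the boundary. The key estimate is Lemma \ref{lem:base}. For a mode $e^{sv+i\xi\cdot x}$ with $\Re s\ge\sigma=\lambda\e\max(|\xi|,\e)$, it bounds the resolvent by $C/\sigma$, uniformly from hydrodynamic to arbitrarily high frequencies. These modes are closed under multiplication, so they span a Banach algebra, on which the linearized equations have a right inverse of norm $C/(\lambda\e^2)$. In section \ref{sec3} we construct the formal expansion and show that the nonlinear terms have Lipschitz constant $C\e^2$ near it. For large $\lambda$, the contraction principle then gives an exact solution.

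\section{The linearized problem}\label{sec2}
The goal of this section is Proposition \ref{prop:inverse}. We first write down the equations, then introduce the function spaces, and then prove the two resolvent estimates, Lemmas \ref{lem:base} and \ref{lem:high}.

\subsection{Reduction of the Einstein equations}
A prime denotes $\partial_z$ and a dot denotes $\partial_v$. The operators $\partial$, $\dv$, $\Delta$ are the Euclidean ones in $x$, and $S^\circ$ is the Euclidean symmetric trace-free part of a $2\times2$ matrix $S$. We abbreviate
\[
\textstyle\int\varphi=\int_0^z\varphi(t)\,dt,\qquad \cI_l\varphi=z^{-l-1}\int z^l\varphi .
\]

Our unknowns are a symmetric trace-free matrix $w(v,z,x)$, a vector $p(v,x)$ and a scalar $m(v,x)$. Put
\[
\textstyle\gamma=\int z^2w,\qquad h=\gamma+(1+\frac12|\gamma|^2)^{1/2}I,
\]
so that $\det h=1$. Let $D$ and $R_h$ be the connection and the scalar curvature of $h$. Define $\beta,q,U,F$ successively by
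\begin{align}
\beta'&=-\tfrac z{16}\tr\big((h^{-1}h')^2\big),\label{eq:beta}\\
q_A'&=2z^{-4}(z^2\partial_A\beta)'-z^{-2}D^Bh'_{AB},\qquad U'=z^2e^{2\beta}h^{-1}q,\label{eq:U}\\
\Big(\frac{F-f}{z^3}\Big)'&=-\frac{3(e^{2\beta}-1)}{z^4}-\frac{e^{2\beta}}{2z^2}\big(R_h-2D^AD_A\beta-2|D\beta|_h^2\big)\label{eq:F}\\
&\qquad-\frac{z^2}2\Big(\frac{\dv U}{z^4}\Big)'+\frac{e^{-2\beta}}{4z^2}|U'|_h^2,\notag
\end{align}
with $\beta=0$, $q=3p$, $U=0$ and $z^{-3}(F-f)=-m$ at $z=0$. The right hand sides are regular at $z=0$, and \eqref{bc} holds with $\Pi=\frac13w|_{z=0}$. Finally let
\begin{align*}
\cS_{AB}={}&z(\dot h_{AB}/z)'-\tfrac{z^2}2(z^{-2}Fh'_{AB})'+z^2h_{C(A}D_{B)}(z^{-2}U^C)'-2e^\beta D_AD_Be^\beta\\
&-\tfrac12e^{-2\beta}(hU')_A(hU')_B+\tfrac12h'_{AB}\dv U+U^CD_Ch'_{AB}\\
&-h'_{C(A}h_{B)E}(D^CU^E-D^EU^C),
\end{align*}
and
\[
\cE(w,p,m)=2z^{-2}\big(\cS-\tfrac12(\tr_h\cS)h\big)^\circ .
\]

\begin{lem}\label{lem:reduction}
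Suppose that $w,p,m$ are smooth, that $\cE(w,p,m)=0$, and that
\begin{equation}\label{cons}
\tfrac23\dot m+\dv p=0,\qquad \dot p+\tfrac13\partial m+\tfrac13\dv w|_{z=0}=0 .
\end{equation}
Then the metric \eqref{bondi} solves \eqref{einstein}.
\end{lem}
\begin{proof}
This is the Bondi--Sachs form of the Einstein equations. Let $Z=\Ric-\frac12R_gg-3g$. Equations \eqref{eq:beta}--\eqref{eq:F} say that $Z_{za}=0$ for every index $a$, and the $h$-trace-free part of $Z_{AB}$ vanishes if and only if that of $\cS$ does. These are the local formulas \cite[(28)--(30), (32)]{MW}, whose variables $u,r,U,V$ are our $-v,1/z,-U,z^{-3}F$. The cosmological constant enters only through the term $-3z^{-4}e^{2\beta}$ in \eqref{eq:F}, see \cite[Sections 2.2--2.3]{CFR}. An $h$-trace-free multiple of $I$ is zero, so $\cE=0$ implies that the $h$-trace-free part of $\cS$ vanishes.

The Bianchi identities now show that $Z_{AB}=0$ and that $z^{-2}Z_{vA}$ is independent of $z$. If $Z_{vA}=0$, they also show that $z^{-2}Z_{vv}$ is independent of $z$ \cite[Section 2.2.2]{CFR}. By \eqref{bc}, the second fundamental form $\mathcal K$ of a level set of $z$ satisfies
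\[
\mathcal K^a_b-(\tr\mathcal K+2)\delta^a_b=\tfrac32z^3T^a_b+O(z^4).
\]
By the Codazzi equation, the values of $z^{-2}Z_{vA}$ and $z^{-2}Z_{vv}$ at $z=0$ are therefore multiples of the components of $\partial_bT^{ab}$; compare \cite[(2.38), (2.52)]{CFR}. These vanish by \eqref{cons}.
\end{proof}

The parts of $q$, $U$, $z^{-3}(F-f)$ and $\cE$ which are linear in $(w,p,m)$ are, respectively,
\begin{equation}\label{linear}
\begin{gathered}
\textstyle q_L=3p-\int\dv w,\qquad U_L=\int z^2q_L,\\
\textstyle\phi=-m-\int\big(\frac1{2z^2}\dv\dv\gamma+\frac{z^2}2(z^{-4}\dv U_L)'\big),\\
\cE_L=2z^{-1}(\dot\gamma/z)'-(fw)'+2\big(z^{-2}(\partial U_L)^\circ\big)'.
\end{gathered}
\end{equation}
We reduce the linear equations to the Regge--Wheeler operator \cite{RW}
\[
L\Psi=2\dot\Psi'-(f\Psi')'-\Delta\Psi-3z\Psi .
\]
Let $E$ be the Fourier multiplier with matrix symbol $E(\xi)=2|\xi|^{-2}\xi\otimes\xi-I$, where $E(0)=0$. It satisfies $\dv E\mu=\partial\mu$.

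\begin{lem}\label{lem:RW}
Let $\Psi,N$ be symmetric trace-free matrices and $\mu=\mu(v,x)$ a scalar such that
\begin{equation}\label{RW}
\textstyle L\Psi=zN+2\int N+2E\mu,\qquad\Psi|_{z=0}=0,\qquad\dot\mu=\frac12\dv\dv\Psi'|_{z=0}.
\end{equation}
Then $w=(\Psi/z)'$, $p=-\frac13\dv\Psi'|_{z=0}$, $m=\mu$ satisfy \eqref{cons} and $\cE_L=N$. Moreover,
\begin{equation}\label{recon}
zw=\Psi'-\cI_0\Psi',\qquad q_L=-\dv\cI_0\Psi',\qquad\phi=-\mu+(\cI_1-\cI_0)\dv\dv\Psi .
\end{equation}
\end{lem}
\begin{proof}
Integration gives $\gamma=z\Psi-2\int\Psi$, $q_L=-z^{-1}\dv\Psi$ and $U_L=-\dv\int z\Psi$. Hence $\phi'=\dv\dv(z^{-2}\int\Psi-2z^{-3}\int z\Psi)$, and \eqref{recon} follows.

In two dimensions $(\partial\dv S)^\circ=\frac12\Delta S$ for symmetric trace-free $S$. Substituting in \eqref{linear}, we get
\[
z\cE_L=L\Psi-\frac2{z^2}\Big(2z\dot\Psi-2{\textstyle\int}\dot\Psi-zf\Psi'+f\Psi-\Delta{\textstyle\int} z\Psi\Big)=(1-2\cI_1)L\Psi,
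\]
where the second equality is an integration by parts. The operator $1-2\cI_1$ annihilates functions independent of $z$ and maps $zN+2\int N$ to $zN$. Thus $\cE_L=N$.

The first equation in \eqref{cons} is the last one in \eqref{RW}. For the second, at $z=0$ we have $w=\frac12\Psi''$ and $2\dot\Psi'-\Psi''=2E\mu$, so $\dot p+\frac13\dv w=-\frac13\partial\mu$ there.
\end{proof}

\subsection{Spaces of analytic functions}\label{sec:spaces}
Let $\lambda\ge1$ and $0<\e\le1/\lambda$, and let $\rho>0$ be a small absolute constant, to be fixed in Lemma \ref{lem:high}. For $n\in\ZZ^2$ put $\langle n\rangle=\max(1,|n|)$ and
\[
\delta=\lambda\e,\qquad k=\e|n|,\qquad\sigma=\lambda\e^2\langle n\rangle,\qquad K=\frac{\langle n\rangle}{\rho\lambda}=\frac\sigma{\rho\delta^2}.
\]
Both $\sigma$ and $K$ are subadditive in $n$, and $\delta k\le\sigma\le K$. \emph{Constants, including those implicit in $\lesssim$, are independent of $\lambda,\e,n$ unless we say otherwise.}

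We measure derivatives in the coordinate $y=1-\exp(-3\int f^{-1})$. The map $z\mapsto y$ is an analytic diffeomorphism of the closed interval $[0,1]$, and $f\partial_z=3(1-y)\partial_y$. Write $a=dy/dz$. For a function $\varphi$ on $[0,1]$ define
\[
|\varphi|_n^2=\int_0^1|\varphi|^2e^{\sigma(1-z)}dy,\qquad\|\varphi\|_n=\sum_{j\ge0}\omega_j|\partial_y^j\varphi|_n,
\]
where
\[
\omega_j=(K+j+1)W_j(K),\qquad W_j(K)=\sum_{l\ge0}\frac{\rho^{j+l}K^l}{(j+l)!}.
\]
We have $W_{j-1}=KW_j+\rho^{j-1}/(j-1)!$ and $\rho^j/j!\le W_j\le\rho W_{j-1}/j$. Therefore
\begin{equation}\label{ratio}
\tfrac14(K+j/\rho)\,\omega_j\le\omega_{j-1}\le(K+j/\rho)\,\omega_j,\qquad j\ge1 .
\end{equation}
Comparing coefficients and using $\binom{i+j}i\binom{l+l'}l\le\binom{i+j+l+l'}{i+l}$ and $1\le\binom{j+l}{j}\le2^{j+l}$, we also obtain
\begin{gather}
\tbinom{i+j}iW_{i+j}(K_1+K_2)\le W_i(K_1)W_j(K_2),\label{submult}\\
(\rho/2)^je^{\rho K/2}\le j!\,W_j(K)\le\rho^je^{\rho K}.\label{size}
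\end{gather}

\begin{lem}\label{lem:calculus}
Fix a function $c$ analytic on $[0,1]$ and an integer $l\ge0$. For small $\rho$,
\begin{equation}\label{calc1}
\|c\varphi\|_n+\|\cI_l\varphi\|_n+\sigma\|z\cI_l\varphi\|_n\lesssim\|\varphi\|_n .
\end{equation}
The constant is independent of $\rho$, and the same bound holds if the sums defining the norms are truncated at any index. With constants depending on $\rho$,
\begin{equation}\label{calc2}
\sum_jW_j\sup_{[0,1]}|e^{\sigma(1-z)/2}\partial_y^j\varphi|\lesssim\|\varphi\|_n,\qquad\|\varphi\psi\|_{n_1+n_2}\lesssim\|\varphi\|_{n_1}\|\psi\|_{n_2}.
\end{equation}
\end{lem}
\begin{proof}
By the Leibniz rule and \eqref{submult} with $K_1=0$, multiplication by $c$ has norm at most $\sum_i(i+1)\rho^i\sup|\partial_y^ic|/i!$. Up to such multiplications, $\cI_l$ is the operator $\varphi\mapsto\int_0^1t^l\varphi(ty)\,dt$. Since the weight is decreasing, the $j$-th derivative of this function has $|\cdot|_n$-norm at most $\int_0^1t^{l+j-1/2}dt\,|\partial_y^j\varphi|_n$.

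For the last term in \eqref{calc1}, the pointwise bound $|z\cI_l\varphi|\le\int|\varphi|$ and Young's inequality give $\sigma|z\cI_l\varphi|_n\lesssim|\varphi|_n$. For the derivatives, use $(z\cI_l\varphi)'=\varphi-l\cI_l\varphi$ and $\sigma\omega_j\le4\omega_{j-1}$.

The first bound in \eqref{calc2} follows from the Sobolev inequality
\[
\sup|e^{\sigma(1-z)/2}\varphi|\lesssim(1+\sigma)|\varphi|_n+|\partial_y\varphi|_n
\]
and $W_j\le\omega_{j+1}/\rho$. For the second, let $K,K_1,K_2$ correspond to $n_1+n_2,n_1,n_2$. By \eqref{submult},
\[
\tbinom{i+j}i\omega_{i+j}(K)\le\omega_i(K_1)W_j(K_2)+W_i(K_1)\omega_j(K_2).
\]
Now apply the Leibniz rule and estimate the factor carrying $W$ in the supremum norm.
\end{proof}

Only finitely many $c$ and $l$ will occur. The set
\[
\Gamma=\{(s,n)\in\CC\times\ZZ^2:\Re s\ge\sigma(n)\}
\]
is closed under addition. Let $\cA$ and $\cA^1$ be the spaces of families $\varphi=(\varphi_{s,n})_{(s,n)\in\Gamma}$ of functions on $[0,1]$ with finite norms
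\[
\|\varphi\|_{\cA}=\sum_\Gamma\|\varphi_{s,n}\|_n,\qquad\|\varphi\|_{\cA^1}=\sum_\Gamma\langle n\rangle\|\varphi_{s,n}\|_n .
\]
By \eqref{calc2}, they are Banach algebras under convolution, with uniformly bounded multiplication. Given a final time $v_*$, we say that $\varphi$ \emph{represents} the function
\begin{equation}\label{represent}
\sum_\Gamma e^{s(v-v_*)+i\e n\cdot x}\varphi_{s,n}(z),\qquad0\le v\le v_* .
\end{equation}
Representatives need not be unique. Convolution represents the product, and we let differential and integral operators act on families term by term. By \eqref{size} and \eqref{calc2}, the function \eqref{represent} extends holomorphically to the region
\begin{equation}\label{domain}
|\Im\e x|<1/(2\lambda),\qquad\operatorname{dist}(y,[0,1])<\rho/2,
\end{equation}
where it is continuous in $v$ and bounded by $C\|\varphi\|_\cA$. Finally, since $\e k\le\sigma$, \eqref{calc1} gives
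\begin{equation}\label{gain}
\|\partial\varphi\|_\cA\lesssim\e\|\varphi\|_{\cA^1},\qquad\|\e\partial(z\cI_l\varphi)\|_\cA\lesssim\|\varphi\|_\cA .
\end{equation}

\subsection{Resolvent estimates}
Fix $(s,n)\in\Gamma$. For $n\ne0$, decompose symmetric trace-free matrices along $E(n)$ and its orthogonal complement. Since $n\cdot E(n)n=|n|^2$, the system \eqref{RW} splits into two scalar problems
\begin{equation}\label{mode}
\begin{gathered}
L\Psi=2s\Psi'-(f\Psi')'+(k^2-3z)\Psi=G+2\mu,\qquad\Psi(0)=0,\\
s\mu=-\tfrac{k^2}2\Psi'(0)\quad\text{(even)},\qquad\qquad\mu=0\quad\text{(odd)}.
\end{gathered}
\end{equation}
For $n=0$ both components are of odd type.

The next proof uses an energy with a boundary term, which is nonnegative by a Hardy inequality. Graf--Holzegel \cite{GH} found such a structure for spherical horizons. Near $z=1$ we use the red-shift multiplier of Dafermos--Rodnianski \cite{DR}.

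\begin{lem}\label{lem:base}
For $G$ analytic on $[0,1]$, each problem \eqref{mode} has a solution which is analytic on $[0,1]$, depends linearly on $G$, and satisfies
\[
|\Psi'|_n\lesssim\sigma^{-1}|G|_n,\qquad|\mu|_n\lesssim(\sigma^{-1}+\delta^{-2})|G|_n .
\]
The constants are independent of $s$, and $\mu$ is regarded as a constant function.
\end{lem}
\begin{proof}
The function $\zeta=z+k^2/3$ satisfies $L\zeta=2s+k^4/3$. We look for a solution
\[
\Psi=\chi+b\zeta,\qquad\mu=(s+k^4/6)b,\qquad b\in\CC .
\]
Then \eqref{mode} becomes $L\chi=G$ and $\chi(0)=-k^2b/3$, together with $b=0$ in the odd case and
\begin{equation}\label{robin}
\big(s^2+\tfrac{k^4}6s+\tfrac{k^2}2\big)b=-\tfrac{k^2}2\chi'(0)
\end{equation}
in the even case. After eliminating $b$, this is one linear condition on $\chi$ at $z=0$. The point $z=1$ is a regular singular point of $L$ with exponents $0$ and $-2s/3$. As $\Re s>0$, the analytic solutions of $L\chi=G$ form an affine line, parametrized by $\chi(1)$. It thus suffices to prove the estimates a priori, because they imply uniqueness and hence existence.

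In both cases the boundary conditions give
\[
\Re\big((\chi'(0)-s\chi(0))\overline{s\chi(0)}\big)=\tfrac23\Re s\,(|s|^2+\tfrac{k^2}2)|b|^2 .
\]
Let $\varpi=e^{\kappa(1-z)}$ with $\kappa\ge0$. Multiplying $L\chi=G$ by $\varpi\overline{s\chi}$ and integrating by parts, we find
\begin{multline}\label{energy}
|s\chi(1)|^2+\Re s\int_0^1\varpi\big(f|\chi'|^2+(k^2-3z)|\chi|^2\big)dz+\tfrac23e^\kappa\Re s\,(|s|^2+\tfrac{k^2}2)|b|^2\\
+\kappa\int_0^1\varpi\big(|s\chi|^2-f\Re(\chi'\overline{s\chi})\big)dz=\Re\int_0^1\varpi G\,\overline{s\chi}\,dz .
\end{multline}

\emph{Low frequencies: $k\le3$.} Here $\sigma\le3$, so $|\cdot|_n$ is equivalent to the $L^2$ norm. In the coordinate $y$ the equation is
\begin{equation}\label{yeq}
(2s+3)\partial_y\chi-3(1-y)\partial_y^2\chi=H,\qquad H=a^{-1}\big(G-(k^2-3z)\chi\big).
\end{equation}
Hence $\partial_y\chi(y)=\frac13\int_0^1t^{2s/3}H(1-t(1-y))\,dt$, and
\[
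|\partial_y\chi(y)|\lesssim\frac1{1-y}\int_y^1(|G|+|\chi|)\,dy\lesssim(1-y)^{-1/2}|G|_n+\sup_{[y,1]}|\chi| .
\]
The inequalities of Gronwall and Hardy give, uniformly in $s$,
\begin{equation}\label{volterra}
\sup|\chi|+|\chi'|_n+|\chi'(0)|\lesssim|\chi(1)|+|G|_n .
\end{equation}

We control $\chi(1)$ by the flux through the horizon. For $k>0$, the identity $-(f\zeta')'+(k^2-3z)\zeta=k^4/3$ implies
\[
\int_0^1\big(f|\chi'|^2+(k^2-3z)|\chi|^2\big)dz+\frac3{k^2}|\chi(0)|^2=\int_0^1\Big(f\zeta^2|(\chi/\zeta)'|^2+\frac{k^4}{3\zeta}|\chi|^2\Big)dz\ge0 .
\]
The boundary term here equals $k^2|b|^2/3$. For $k=0$ we have $\chi(0)=0$, and the first integral is nonnegative by a limiting argument. So \eqref{energy} with $\kappa=0$ and \eqref{volterra} yield
\[
|s||\chi(1)|^2\lesssim|G|_n(|\chi(1)|+|G|_n).
\]
Thus the left side of \eqref{volterra} is $\lesssim(1+|s|^{-1})|G|_n\lesssim\sigma^{-1}|G|_n$.

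In the even case, divide the polynomial in \eqref{robin} by $s$ and take the real part. This shows that its modulus is at least $\sigma(|s|^2+k^2/2)/|s|$. Therefore
\[
(1+|s|)|b|\lesssim\frac{k^2(1+|s|)^2}{\sigma(|s|^2+k^2)}|G|_n\lesssim\sigma^{-1}|G|_n,
\]
and both estimates follow.

\emph{High frequencies: $k\ge3$.} Here $\sigma=\delta k$ and $k^2-3z\ge\frac23k^2$. Take $\kappa=\sigma$ in \eqref{energy}. Since $\Re s\ge\sigma$ and $0\le f\le1$, the cross term can be absorbed, and we get
\begin{equation}\label{high1}
(|s|+k)(|\chi|_n+|b|_n)+|f^{1/2}\chi'|_n\lesssim\sigma^{-1}|G|_n .
\end{equation}
To remove the factor $f^{1/2}$, multiply $L\chi=G$ by $z\varpi\overline{\chi'}$ and integrate the real part by parts. The coefficient of $\varpi|\chi'|^2$ is
\[
2z\Re s+\tfrac32z^3+\tfrac12f(1-\sigma z)\ge\tfrac12(1+\sigma)z .
\]
The only boundary term is $\frac12(k^2-3)|\chi(1)|^2\ge0$, and the coefficient of $|\chi|^2$ is $-\frac12(z\varpi(k^2-3z))'\ge-\frac12k^2\varpi$. Hence
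\[
|z^{1/2}\chi'|_n\lesssim k|\chi|_n+(1+\sigma)^{-1}|G|_n\lesssim\sigma^{-1}|G|_n .
\]
As $z+f\ge1$ and $\Psi'=\chi'+b$, this and \eqref{high1} prove the first estimate. Next, $|\Psi|_n\lesssim\sigma^{-1}|\Psi'|_n$ by Young's inequality. So
\[
|\mu|_n\lesssim|sb|_n+k^2|b\zeta|_n\le|sb|_n+k^2|\chi|_n+k^2|\Psi|_n\lesssim(\sigma^{-1}+\delta^{-1}+\delta^{-2})|G|_n .\qedhere
\]
\end{proof}

Each differentiation of \eqref{yeq} increases the damping. This is the enhanced red-shift effect, see Warnick \cite{Wa}, and it allows us to sum over all derivatives.

\begin{lem}\label{lem:high}
If $\rho$ is a sufficiently small absolute constant, the solution in Lemma \ref{lem:base} satisfies
\[
\|\Psi'\|_n\lesssim\sigma^{-1}\|G\|_n,\qquad\|\Psi''\|_n+\|s\Psi'\|_n+\|\mu\|_n\lesssim(\sigma^{-1}+\delta^{-2})\|G\|_n .
\]
\end{lem}
\begin{proof}
Put $H_1=a^{-1}(2\mu-(k^2-3z)\Psi)$ and $\psi_j=\partial_y^{j+1}\Psi$. Writing \eqref{mode} as in \eqref{yeq} and differentiating, we obtain
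\[
(2s+3j+3)\psi_j-3(1-y)\partial_y\psi_j=\partial_y^j(a^{-1}G+H_1).
\]
Multiply by $e^{\sigma(1-z)}\overline{\psi_j}$ and integrate the real part in $y$. The boundary term at $y=0$ is nonnegative, and the coefficient of $e^{\sigma(1-z)}|\psi_j|^2$ is $2\Re s+3j+\frac32-\frac12\sigma f\ge\sigma+j$. Thus
\[
(\sigma+j)|\psi_j|_n\le|\partial_y^j(a^{-1}G+H_1)|_n .
\]

For the moment truncate all norms at $j\le j_0$, and let $S=\sum_{j=1}^{j_0}(\sigma+j)\omega_j|\psi_j|_n$. By \eqref{ratio} and \eqref{calc1}, with constants independent of $\rho$ and $j_0$,
\[
S\lesssim\|G\|_n+\frac{\|\partial_yH_1\|_n}{K+1/\rho}\lesssim\|G\|_n+\frac{\|\mu\|_n+(1+k^2)\|\psi_0\|_n}{K+1/\rho}.
\]
Now $K+1/\rho=\rho^{-1}\sigma(\sigma^{-1}+\delta^{-2})$ and $1+k^2\le\rho(1+\sigma)(K+1/\rho)$. Also
\[
(1+\sigma)\|\psi_0\|_n\le(1+\sigma)\omega_0|\psi_0|_n+S .
\]
Lemma \ref{lem:base} therefore gives $S\lesssim(1+\sigma^{-1})\|G\|_n+\rho S$. We fix $\rho$ so small that the last term is absorbed, and let $j_0\to\infty$. This proves $S\lesssim(1+\sigma^{-1})\|G\|_n$ and the estimate for $\Psi'$.

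By \eqref{ratio} and $\delta\le1$,
\[
\|\psi_1\|_n\le\frac1\rho\sum_{j\ge1}(\sigma\delta^{-2}+j)\omega_j|\psi_j|_n\le\frac{\sigma\delta^{-2}+1}{\rho(\sigma+1)}S,
\]
which bounds $\Psi''$. The bound for $\mu$ is in Lemma \ref{lem:base}. Finally $k^2\|\Psi\|_n\lesssim k^2\sigma^{-2}\|G\|_n\le\delta^{-2}\|G\|_n$ by \eqref{calc1}, and \eqref{mode} then bounds $s\Psi'$.
\end{proof}

The nonlinear terms will be expressed through the following linear functions of $(w,p,m)$:
\begin{equation}\label{YQ}
Y=(\theta,\ \theta',\ \dot\theta,\ z\partial q_L,\ \phi),\qquad Q=\e^{-1}q_L,\qquad\text{where }\theta=zw .
\end{equation}
We measure $\theta$ in $\cA^1$, and the other components of $Y$ and $Q$ in $\cA$.

\begin{prop}\label{prop:inverse}
There is a linear map which assigns to each symmetric trace-free $N\in\cA$ a term by term solution $(\Psi,\mu)$ of \eqref{RW}, such that
\[
\|\Psi'\|_{\cA^1}+\|\Psi''\|_\cA+\|\dot\Psi'\|_\cA+\|\mu\|_\cA+\|Y\|+\|Q\|\lesssim\frac{\|N\|_\cA}{\lambda\e^2}.
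\]
Here $Y=Y(N)$ and $Q=Q(N)$ are given by \eqref{recon} and \eqref{YQ}.
\end{prop}
\begin{proof}
Apply Lemma \ref{lem:high} to each term of $zN+2\int N$. Since $\langle n\rangle\sigma^{-1}=(\lambda\e^2)^{-1}\ge\delta^{-2}$, this bounds the first four norms. By \eqref{gain}, $\|\partial^2\Psi\|_\cA=\|\partial\int\partial\Psi'\|_\cA\lesssim\|\Psi'\|_{\cA^1}$. The bounds for $Y$ and $Q$ now follow from \eqref{recon}, $\theta'=\Psi''-\cI_1\Psi''$ and $z\partial q_L=-\partial\dv\Psi$.
\end{proof}

\section{The Navier--Stokes limit}\label{sec3}
We deduce Theorem \ref{thm:main} from the following more precise statement.

\begin{thm}\label{thm:expansion}
Let $(u,P)$ be as in Theorem \ref{thm:main}. There are $\tau_*>0$, $z_*>1$ and functions $w_j(\tau,z,X)$, $p_j(\tau,X)$, $m_j(\tau,X)$, $j\ge0$, with
\begin{equation}\label{leading}
p_0=u,\qquad m_0=3P+\tfrac32|u|^2,\qquad w_0=3(u\otimes u)^\circ-\frac{2(\nabla u)^\circ}{1+z+z^2},
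\end{equation}
such that the following holds. For every $J\ge2$ and $0<\e<\e_J$, there is a smooth solution of $\cE=0$ and \eqref{cons} on $[0,\tau_*\e^{-2}]\times[0,z_*]\times\TT^2_\e$ satisfying
\[
(w,p,m)=\sum_{j<J}\e^{2j}(\e^2w_j,\ \e p_j,\ \e^2m_j)+O(\e^{2J}),\qquad(\tau,X)=(\e^2v,\e x).
\]
The error bound holds uniformly, with any number of derivatives in $X$ and $z$.
\end{thm}

\subsection{The formal expansion}
Choose $0<r\le1$ such that the initial velocity lies in the Banach algebra $B_r$ with norm $\sum_ne^{r|n|}|\hat u_n|$. On $B_r$ the Leray projection is bounded and $\nabla e^{\tau\Delta/3}$ has norm $O(\tau^{-1/2})$. Picard iteration therefore shows that $u\in C([0,\tau_0];B_r)$ for some $\tau_0\in(0,1]$.

Let $\cF$ be the space of smooth functions of $\tau\in[0,\tau_0]$ with values in functions which are periodic in $X$, real at real points, and holomorphic in
\[
|\Im X|<r,\qquad\operatorname{dist}(z,[0,1])<\tfrac14 .
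\]
By \eqref{ns}, $u,P\in\cF$. We may assume that $\rho$ was chosen so small that the inverse of $z\mapsto y$ is holomorphic near $\{\operatorname{dist}(y,[0,1])\le2\rho\}$ and maps this set into $\{\operatorname{dist}(z,[0,1])<\frac18\}$. For $c\in\cF$, let $[c]$ be the supremum of $|c|+|\partial_\tau c|+|\partial_\tau^2c|$ over $|\Im X|\le\frac78r$, $\operatorname{dist}(z,[0,1])\le\frac18$. We use the same notation for functions defined only near this set.

\begin{lem}\label{lem:formal}
There are $w_j,p_j,m_j\in\cF$ satisfying \eqref{leading} such that, for every $J\ge1$,
\begin{equation}\label{approx}
(w_*,p_*,m_*)=\sum_{j<J}\e^{2j}(\e^2w_j,\e p_j,\e^2m_j)+\e^{2J}\big(\e^2(w_J+Em_J),\ \e p_J,\ 0\big)
\end{equation}
solves \eqref{cons} exactly, and $[\cE(w_*,p_*,m_*)]\le C_J\e^{2J+2}$ for small $\e$.
\end{lem}
\begin{proof}
Give $p$ and $\partial$ weight one, and give $w$, $m$ and $\partial_v$ weight two. By \eqref{eq:beta}--\eqref{eq:F}, the Taylor series of $q$ and $U$ contain only terms of odd weight, and those of $h,\beta,F,\cE$ only terms of even weight. Since $U=z^3p$ up to weight three,
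\[
\cE=-(fw)'+2(\partial p)^\circ-9z^2(p\otimes p)^\circ+(\text{terms of weight}\ge4).
\]
Substitute the formal series $\sum_j\e^{2j}(\e^2w_j,\e p_j,\e^2m_j)$. The terms of weight at least four contribute to the coefficient of $\e^{2j+2}$ a function $R_j\in\cF$ which involves only indices less than $j$, with $R_0=0$. That coefficient vanishes if
\begin{equation}\label{wj}
w_j=-\frac{2(\nabla p_j)^\circ}{1+z+z^2}+3\sum_{i=0}^j(p_i\otimes p_{j-i})^\circ+\frac1f\int_1^zR_j .
\end{equation}
The last term is holomorphic at $z=1$. With $m_{-1}=0$, and with derivatives taken in $X$, the equations \eqref{cons} become
\begin{equation}\label{hier}
\begin{gathered}
\dv p_j=-\tfrac23\partial_\tau m_{j-1},\\
\partial_\tau p_j-\tfrac13\Delta p_j+\sum_{i=0}^j\dv(p_i\otimes p_{j-i})^\circ+\tfrac13\nabla m_j=\tfrac13\dv\int_0^1R_j\,dz .
\end{gathered}
\end{equation}
For $j=0$ these are the Navier--Stokes equations with $P=\frac13m_0-\frac12|u|^2$. Our normalization of $P$ says that $m_0$ has mean zero.

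Let $j\ge1$, and suppose that $m_{j-1}$ has mean zero. The first equation in \eqref{hier} determines the gradient part of $p_j$. The Leray projection of the second is a forced linearized Navier--Stokes equation for the divergence-free part, which we solve with zero initial value. Its Duhamel form is a linear Volterra equation with kernel $O(\tau^{-1/2})$ in each $B_{r'}$, $r'<r$. It is thus solvable on all of $[0,\tau_0]$, and the equation shows that $p_j\in\cF$. The gradient part of the second equation then determines $m_j\in\cF$ with mean zero.

Since $\dv Em_J=\nabla m_J$, the truncation \eqref{approx} satisfies \eqref{cons} exactly. As a function of $(\tau,z,X)$, $\cE(w_*,p_*,m_*)$ is analytic in $\e^2$ near $0$ for the norm $[\,\cdot\,]$. Its coefficients of order less than $\e^{2J+2}$ vanish by \eqref{wj}.
\end{proof}

From now on we assume
\begin{equation}\label{times}
\lambda\ge\max(4/r,1/\tau_0),\qquad\tau_*=\frac r{4\lambda},\qquad v_*=\tau_*\e^{-2}.
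\end{equation}

\begin{lem}\label{lem:embed}
If $[c]<\infty$, then $c(\e^2v,z,\e x)$ has a representative in $\cA^1$ of norm at most $C_r[c]$. The constant is independent of $\lambda$ and $\e$.
\end{lem}
\begin{proof}
Let $\hat c_n(\tau,z)$ be the Fourier coefficients in $X$. We have $\sigma\le\rho K\le r\langle n\rangle/4$. Cauchy's estimates and \eqref{size} give, for $i\le2$,
\[
\|\partial_\tau^i\hat c_n\|_n\le C_r[c]\langle n\rangle e^{\rho K+\sigma/2-7r|n|/8}\le C_r[c]\langle n\rangle e^{-r|n|/2}.
\]
Extend $e^{\sigma(v_*-v)}\hat c_n(\e^2v,z)$ from $[0,v_*]$ to an even $2v_*$-periodic function, and write its Fourier series as $\sum_{l\in\ZZ}c_{l,n}(z)e^{i\pi l(v-v_*)/v_*}$. Since $\sigma v_*=r\langle n\rangle/4$, two integrations by parts on $[0,v_*]$ give
\[
\|c_{l,n}\|_n\le C_r[c](1+l^2)^{-1}\langle n\rangle^3e^{-r|n|/4}.
\]
Placing $c_{l,n}$ at $(\sigma+i\pi l/v_*,n)\in\Gamma$ produces the representative.
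\end{proof}

\subsection{The nonlinear terms}
In the next lemma the components of $Y$ and $Q$ are treated as independent variables.

\begin{lem}\label{lem:nonlinear}
Let $B>0$. For $\e$ small in terms of $B$, there is a map $\cN$ from the set $\{\|Y\|\le2B\e^2,\ \|Q\|\le2B\}$ to $\cA$, with Lipschitz constant at most $C_B\e^2$, which has the following property. Whenever $(Y,Q)$ represents the quantities \eqref{YQ} of some $(w,p,m)$, the family $\cN(Y,Q)$ represents $\cE-\cE_L$. The constant $C_B$ is independent of $\lambda$.
\end{lem}
\begin{proof}
We follow the construction of $\cE$, keeping track of powers of $z$ and $\e$. Define three classes of maps from the given set to $\cA$:
\[
\begin{array}{c|ccc}
&\cO_0&\cO_1&\cO_2\\\hline
\text{supremum}&O(1)&O(\e^2)&O(\e^2)\\
\text{Lipschitz constant}&O(1)&O(1)&O(\e^2)
\end{array}
\]
Define $\cO_i^1$ in the same way with $\cA^1$ in place of $\cA$. We say that a quantity lies in $z^l\cO_i$ if, after division by $z^l$, it is represented by such a map of $(Y,Q)$. The algebra property gives
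\[
\e^2\cO_0\subset\cO_2\subset\cO_1\subset\cO_0,\qquad\cO_0\cO_i\subset\cO_i,\qquad\cO_1\cO_1\subset\cO_2,
\]
and likewise for $\cO_i^1$. For small $\e$, we may substitute elements of $\cO_1^1$ in convergent power series. By \eqref{calc1} and \eqref{gain},
\[
\textstyle\partial\cO_i^1\subset\e\cO_i,\qquad\int z^l\cO_i\subset z^{l+1}\cO_i,\qquad\int z^l\cO_i^1\subset z^{l+1}\cO_i^1,\qquad\partial\int\e z^l\cO_i\subset z^l\cO_i .
\]

\emph{The metric $h$.} From $\gamma'=z\theta$ and $\partial^2h=\partial\int\partial h'$ we get
\begin{gather*}
\gamma,\ h^{\pm1}-I\in z^2\cO_1^1,\qquad h'\in z\cO_1^1,\qquad h''\in\cO_1,\qquad\dot h\in z^2\cO_1,\\
\dot h',\ \partial^2h,\ \partial^2\gamma\in z\cO_1,\qquad(h-\gamma)'\in z^3\cO_2^1,\qquad\partial^2(h-\gamma)\in z^3\cO_2 .
\end{gather*}
The Christoffel symbols of $h$ lie in $\e z^2\cO_1$. Consequently
\[
R_h-\dv\dv\gamma\in z^3\cO_2,\qquad D^Bh'_{AB}-(\dv\gamma')_A\in\e z^3\cO_2 .
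\]

\emph{The function $\beta$.} By \eqref{eq:beta}, $\beta'\in z^3\cO_2^1$. Hence $\beta\in z^4\cO_2^1$ and $\partial^2\beta\in z^3\cO_2$.

\emph{The vector $U$.} By \eqref{eq:U}, $(q-q_L)'\in\e z\cO_2$. Hence $q-q_L\in\e z^2\cO_2$ and $\partial(q-q_L)\in z\cO_2$. Since $q_L=\e Q$ and $z\partial q_L$ is a component of $Y$,
\[
q\in\e\cO_0,\qquad U'\in\e z^2\cO_0,\qquad U\in\e z^3\cO_0,\qquad\partial U_L'\in z\cO_1,\qquad\partial U_L\in z^2\cO_1 .
\]
Put $M=e^{2\beta}h^{-1}$, so that $M-I\in z^2\cO_1^1$. Then
\[
\partial(U-U_L)'=z^2(\partial M)q+z(M-I)(z\partial q_L)+z^2M\partial(q-q_L)\in z^3\cO_2,
\]
and $\partial(U-U_L)\in z^4\cO_2$.

\emph{The function $F$.} By the above, the right side of \eqref{eq:F} minus $\phi'$ lies in $\cO_2$. Moreover $\phi\in\cO_1$, and
\[
z\phi'=-\frac{\dv\dv\gamma+\dv U_L'}{2z}+\frac{2\dv U_L}{z^2}\in\cO_1 .
\]
Thus $F-f\in z^3\cO_1$ and $(F-f)'\in z^2\cO_1$.

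\emph{The tensor $\cS$.} Let
\[
\cS_0=z(\dot h/z)'-\tfrac{z^2}2(z^{-2}fh')'+z^2\big(z^{-2}\partial_{(A}U_{L,B)}\big)' .
\]
Then $\cS_0\in\cO_1$, and $2z^{-2}\cS_0^\circ=\cE_L$ because $h^\circ=\gamma$. The first terms of $\cS$ and $\cS_0$ agree. The second terms differ by a combination of $(F-f)h''$, $(F-f)'h'$ and $(F-f)h'/z$. The third terms differ by the symmetric part of
\[
(hDU'-\partial U_L')-2z^{-1}(hDU-\partial U_L).
\]
These differences lie in $z^3\cO_2$. So do $DDe^\beta$, $U'\otimes U'$, $h'\otimes DU$ and $U\otimes Dh'$, which make up the remaining terms of $\cS$. Hence $\cS-\cS_0\in z^3\cO_2$, and
\[
\cE-\cE_L=2z^{-2}(\cS-\cS_0)^\circ-z^{-2}\gamma\tr_h\cS\in\cO_2 .\qedhere
\]
\end{proof}

\subsection{The exact solution}
\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Consider the quantities \eqref{YQ} of the approximate solution \eqref{approx}. Both $\e^{-2}Y$ and $Q$ are polynomials in $\e^2$ with coefficients in $\cF$, and their constant terms depend only on $w_0,p_0,m_0$. By Lemma \ref{lem:embed}, for $\e$ small in terms of $J$ they have representatives with
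\[
\|Y_*\|\le B\e^2,\qquad\|Q_*\|\le B .
\]
Here $B$ depends only on $r$ and the norm of the initial velocity in $B_r$. In particular, it is independent of $\lambda$ and $J$. By Lemmas \ref{lem:formal} and \ref{lem:embed}, $\cE(w_*,p_*,m_*)$ has a representative $\cE_*$ with $\|\cE_*\|_\cA\le C_J\e^{2J+2}$.

Using Proposition \ref{prop:inverse}, define
\[
\Phi(N)=-\cE_*-\cN\big(Y_*+Y(N),Q_*+Q(N)\big)+\cN(Y_*,Q_*)
\]
for symmetric trace-free $N$ with $\|N\|_\cA\le2C_J\e^{2J+2}$. On this ball $\|Y(N)\|+\|Q(N)\|\lesssim C_J\e^{2J}$. Since $J\ge2$, the map $\Phi$ is well defined for small $\e$. By Proposition \ref{prop:inverse} and Lemma \ref{lem:nonlinear}, its Lipschitz constant is at most
\[
C_B\e^2\cdot\frac C{\lambda\e^2}=\frac{CC_B}\lambda .
\]
We now fix $\lambda\ge2CC_B$ as in \eqref{times}. This fixes $\tau_*$, independently of $J$ and $\e$. Then $\Phi$ is a contraction of the ball and has a fixed point $N$. All our constructions commute with the conjugation $\varphi_{s,n}\mapsto\overline{\varphi_{\bar s,-n}}$, so the functions obtained from $N$ are real.

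Let $(w,p,m)$ be the sum of $(w_*,p_*,m_*)$ and the triple associated with $N$ by Proposition \ref{prop:inverse} and Lemma \ref{lem:RW}. The series for $\Psi'$, $\dot\Psi'$ and $\mu$ converge uniformly in \eqref{domain}, with sums $O(\e^{2J})$, and $\dot\mu$ is given by \eqref{RW}. Thus $(w,p,m)$ is $C^1$ in $v\in[0,v_*]$ with values in holomorphic functions on \eqref{domain}. Choose $z_*>1$ in the interior of that region. Cauchy's estimates give the stated error bound. The equations \eqref{cons} hold by linearity. The function $\cE(w,p,m)$ is represented by $N-\Phi(N)=0$. So it vanishes for $z\in[0,1]$, and hence for $z\le z_*$ by analyticity.

It remains to prove smoothness in $v$. Since $\tr(h^{-1}\dot h)=0$, the terms of $\cE$ which contain a $v$-derivative are
\[
2z^{-1}(\dot\gamma/z)'-z^{-2}\gamma\tr(h^{-1}h'h^{-1}\dot h).
\]
Thus $\cE=0$ is a regular linear differential equation in $z$ for $\dot\gamma/z$, with zero initial value. Its coefficients and source are built from $(w,p,m)$ without $v$-derivatives. If $(w,p,m)$ is $C^l$ in $v$ with values in holomorphic functions, then so is $\dot w$, and by \eqref{cons} so are $\dot p$ and $\dot m$. Smoothness follows by induction.
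\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $J=2$ in Theorem \ref{thm:expansion}. The resulting metric satisfies \eqref{bc} by construction and \eqref{einstein} by Lemma \ref{lem:reduction}. By \eqref{leading},
\[
\Pi=\e^2\big((u\otimes u)^\circ-\tfrac23(\nabla u)^\circ\big)+O(\e^4),\qquad m=\e^2\big(3P+\tfrac32|u|^2\big)+O(\e^4),
\]
and $p=\e u+O(\e^3)$. This is the asserted expansion of $T$. The estimates for $h,\beta,U,F$ follow by integrating \eqref{eq:beta}--\eqref{eq:F}.

The future null normals of a torus $\{v,z=\mathrm{const}\}$ are $\partial_z$ and $\partial_v+U^A\partial_A-\frac12F\partial_z$. The area density is $z^{-2}$, so their expansions are $-2/z$ and $F/z+\dv U=f/z+O(\e^2)$. Both are negative at $z=z_*$ when $\e$ is small.
\end{proof}

\end{document}
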